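# A Littlewood–Richardson rule for the equivariant quantum K-theory of Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertiger, Ehrlich, Milićević and Taipale gave a positive rule for multiplying by a row or column class in the equivariant quantum cohomology of a Grassmannian. We give a positive rule for the product of any two Schubert classes in equivariant quantum K-theory. Up to its predicted sign, each structure constant is a sum of positive weights over the puzzles with one prescribed boundary. This proves the equivariant positivity conjecture for the quantum K-theory of type A Grassmannians.

## 1. Introduction

Let $X=\mathrm{Gr}(k,n)$, let $T\subset GL_n$ be the diagonal torus, and write $\Gamma=K_T(\mathrm{pt})=\mathbb Z[t_1^{\pm1},\dots,t_n^{\pm1}]$ with $t_i=[\mathbb C\mathbf e_i]$.

We encode a partition in the $k\times(n-k)$ rectangle as a word $\lambda=\lambda_1\cdots\lambda_n$. Trace its boundary from the southwest corner, writing $0$ for a step up and $2$ for a step right. Then $|\lambda|$ counts the pairs in which a $2$ precedes a $0$, and $\varnothing=0^k2^{n-k}$. The side of the Durfee square, $\operatorname{dur}\lambda$, is the number of $2$'s among the first $k$ letters.

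Let $X^\lambda$ and $X_\lambda$ be the orbit closures of $\langle \mathbf e_i:\lambda_i=0\rangle$ under the lower and upper triangular groups. Let $\mathcal O^\lambda$ and $\mathcal O_\lambda$ be the classes of their structure sheaves. In the equivariant quantum K-theory ring $QK_T(X)$ of Givental and Lee, write
$$\mathcal O^\lambda\star\mathcal O^\mu=\sum_{\nu,d}N_{\lambda\mu}^{\nu,d}\,q^d\,\mathcal O^\nu,\qquad N_{\lambda\mu}^{\nu,d}\in\Gamma .$$
These constants determine the structure constants $c_{\lambda\mu}^{\nu,d}$ of $QH_T^*(X)$: substitute $t_i=e^{-y_i}$ and take the part of degree $|\lambda|+|\mu|-|\nu|-nd$.

### 1.1 Previous results

* **Equivariant quantum cohomology.** The main theorem of [BEMT] is a positive formula for $c_{\lambda\mu}^{\nu,d}$ when $\lambda$ is a row or a column. A positive rule for all $\lambda$ follows from [BM] and Buch's puzzle rule for two-step flag varieties [Bu].
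* **Degree zero.** Positive rules for $N_{\lambda\mu}^{\nu,0}$ are due to Pechenik–Yong [PY] and Wheeler–Zinn-Justin [WZ]. Knutson and Zinn-Justin [KZ1] treat two-step flag varieties. Combining their rule with [BM] computes $N_{\lambda\mu}^{\nu,d}$, but with cancellation.
* **Non-equivariant quantum K-theory.** There are rules for rows and columns [BM], for hooks [Ho], and for $\mathrm{Gr}(3,n)$ [LLSY]. Buch, Chaput, Mihalcea and Perrin [BCMP2] proved geometrically that the signs alternate.
* **Equivariant quantum K-theory.** Positive rules are known for one box [BCMP1] and, by recent work of Fan, Guo, Li and Xiong, for rows and columns [FGLX]. The latter covers all type A flag varieties; see also [NNS]. Gorbounov, Korff and Mihalcea [GKM] give formulas for all $N_{\lambda\mu}^{\nu,d}$, which are not cancellation-free.

The equivariant positivity conjecture ([BCMP1, Conjecture 2.2]; see also [FGLX, §2.1]) asserts that
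$$(-1)^{|\nu|+nd-|\lambda|-|\mu|}N_{\lambda\mu}^{\nu,d}\in\mathbb Z_{\ge0}\Big[\tfrac{t_2}{t_1}-1,\dots,\tfrac{t_n}{t_{n-1}}-1\Big].\tag{1}$$
To our knowledge, (1) was open, and no positive rule for all the constants was known even at $t_1=\dots=t_n=1$. We give such a rule and deduce (1).

### 1.2 The rule

Cut an upright equilateral triangle of side $n$ into $n$ unit triangles along its base and $\binom n2$ vertical rhombi. A rhombus has *position* $(i,j)$, with $i<j$, if moving southwest from it leads to the $i$-th base triangle and moving southeast leads to the $j$-th.

Edges carry labels $0,\dots,7$. In a pair $ab$, the label $a$ is always on an edge of direction $/$ and $b$ on an edge of direction $\backslash$.

**Table 1.**

| $c$ | rank 0 | rank 1 | rank 2 | rank 3 |
|---|---|---|---|---|
| 0 | 31 | 00 | 74 | 52 |
| 1 | 11 | 03 | 42 | 76 △ |
| 2 | 14 | 22 | 36 | 05 |
| 3 | 10 | 33 ▽ | 62 | 75 △ |
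| 4 | 21 | 07 | 44 ▽ | 56 △ |
| 5 | 20 | 37 ▽ | 64 ▽ | 55 △ |
| 6 | 17 △ | 23 | 66 △ | 45 △ |
| 7 | 61 △ | 40 | 77 × | 53 ▽ |

An entry $ab$ in row $c$ is a *triangular piece* with horizontal label $c$. Unmarked pieces may point up or down. Pieces marked △ may only point up, pieces marked ▽ may only point down, and the entry marked × is never used.

An *equivariant piece* is a vertical rhombus with both $/$ edges labelled $a$ and both $\backslash$ edges labelled $b$, where
$$ab\in\{01,\,02,\,04,\,06,\,12,\,32,\,34,\,72\}.$$

A *puzzle* is a tiling of the big triangle by these pieces with matching labels. Its weight $\operatorname{wt}(P)$ is the product over all positions $(i,j)$ of
$$\begin{cases}t_j/t_i-1&\text{for an equivariant piece,}\\ t_j/t_i&\text{for two triangles, the upper of greater rank than the lower,}\\ 1&\text{otherwise.}\end{cases}$$
Its *excess* $\operatorname{ex}(P)$ is the number of marked triangles, counting $66$ twice, minus the number of equivariant pieces.

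Fix $d\ge0$. Let $\lambda^\flat$ be $\lambda$ with its first $d$ twos replaced by $3$. Let $\mu^\sharp$ be $\mu$ with its first $d$ twos replaced by $3$ and its last $d$ zeros replaced by $4$. If $\operatorname{dur}\mu\ge d$, let $\mathcal P_{\lambda\mu}^{\nu,d}$ be the set of puzzles with northwest side $\lambda^\flat$, northeast side $\mu^\sharp$ and base $\nu$, all read from left to right. If $\operatorname{dur}\mu<d$, let this set be empty.

**Theorem 1.** *For all $\lambda,\mu,\nu$ and $d\ge0$,*
$$(-1)^{|\nu|+nd-|\lambda|-|\mu|}\,N_{\lambda\mu}^{\nu,d}=\sum_{P\in\mathcal P_{\lambda\mu}^{\nu,d}}\operatorname{wt}(P).$$
*Every puzzle in the sum has excess $|\nu|+nd-|\lambda|-|\mu|$.*

**Corollary 2.**

1. *The positivity conjecture (1) holds.*
2. *The structure constant of the non-equivariant ring $QK(X)$ is $(-1)^{|\nu|+nd-|\lambda|-|\mu|}$ times the number of puzzles in $\mathcal P_{\lambda\mu}^{\nu,d}$ without equivariant pieces.*
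3. *In $QH_T^*(X)$ we have $c_{\lambda\mu}^{\nu,d}=\sum_P\prod(y_j-y_i)$. The sum is over the puzzles in $\mathcal P_{\lambda\mu}^{\nu,d}$ without marked triangles, and the product is over their equivariant pieces.*

*Proof.* For $i<j$, both $t_j/t_i$ and $t_j/t_i-1$ lie in the semiring in (1). For part 2, set $t_i=1$. For part 3, a puzzle with $e$ equivariant pieces has weight of order $e$ in the $y_i$. The excess formula gives $e\ge|\lambda|+|\mu|-|\nu|-nd$, with equality exactly when there are no marked triangles. ∎

The coefficients computed in [BEMT] are the case of part 3 in which $\lambda$ is a row or a column. Their $t_i$ is our $y_i$. The two formulas group the terms differently.

**Examples.** On $\mathbb P^1$, take $\lambda=\mu=20$ and $d=1$. There is one puzzle. Its rhombus is $03$ over $11$, and its base triangles are $31$ and $14$. So the quantum term of $\mathcal O^{(1)}\star\mathcal O^{(1)}$ is $q\,t_2/t_1$.

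On $\mathrm{Gr}(2,4)$, the term $-(t_4/t_1)\,q\,\mathcal O^{(1)}$ of $\mathcal O^{(1)}\star\mathcal O^{(2,1)}$ comes from the following puzzle, with sides $0302$ and $3024$ and base $0202$. Rhombi are written as upper/lower.

```
              23/23
         03/11     20/64
    31/00     14/05     62/10
00        05        00        14
```

### 1.3 Method and credit

We show that the quantum product and the puzzle product both commute with the action of $S_n$, and that they agree at one torus-fixed point. Weyl group recursions are used in this way in [KZ1] and [FGLX], among other places.

The unmarked and equivariant pieces are those of two-step puzzles [Bu]. The idea of obtaining such puzzles as twisted limits of $R$-matrices of type $D_4^{(1)}$ is due to Knutson and Zinn-Justin [KZ1, KZ2]. The subtraction of a divisor in §2 follows an idea of [BCMP1, BCMP2].

There are two new ingredients. One is the boundary condition $(\lambda^\flat,\mu^\sharp,\nu)$, which is not that of a product on a two-step flag variety. The other is a matching choice of positive roots of $D_4$, which produces the ranks and marks in Table 1.

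## 2. The quantum product at one fixed point

### 2.1 Standard facts

Let $\mathcal S$ be the tautological subbundle, and put $t^\lambda=\prod_{\lambda_i=0}t_i$.

**(G1)** A projection of flag varieties maps a Schubert variety onto a Schubert variety. The derived pushforward of its structure sheaf is the structure sheaf of the image [BK, §3.3].

**(G2)** $\chi(\mathcal O^\lambda\cdot\det\mathcal S\cdot\mathcal O_\gamma)=t^\lambda\delta_{\lambda\gamma}$. Indeed, a Plücker coordinate cuts out the reduced boundary of $X^\lambda$, and the ideal sheaves of these boundaries are dual to the $\mathcal O_\gamma$ [GK, §2].

**(G3)** The group $S_n$ acts $\Gamma$-semilinearly on $K_T(X)$, with $(w\xi)|_{wx}=w(\xi|_x)$ at fixed points $x$. Let $J(z)$ be the linear operator on two-letter words that fixes $00,02,22$ and sends
$$20\longmapsto z\cdot 20+(1-z)\cdot02 .$$
Let $J_\lambda^{\lambda'}$ be the coefficient of $\lambda'$ when $J(t_{i+1}/t_i)$ acts on letters $i,i+1$ of $\lambda$. Then, by [MNS, §5],
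$$\mathcal O^\lambda=\sum_{\lambda'}J_\lambda^{\lambda'}\,s_i(\mathcal O^{\lambda'}).\tag{2}$$

**(G4)** Let $I_d$ be the three-point equivariant K-theoretic Gromov–Witten invariant of degree $d$. The product $\xi\star\eta=\sum_d q^d(\xi\star\eta)_d$ is defined by
$$\sum_{e=0}^dI_e\big((\xi\star\eta)_{d-e},\zeta,1\big)=I_d(\xi,\eta,\zeta)\quad\text{for all }\zeta.\tag{3}$$
Each $I_d$ commutes with $S_n$. By induction on $d$, so does each product $(\xi\star\eta)_d$.

Let $Y_d$ be the variety of pairs $A\subset B\subset\mathbb C^n$ of dimensions $\max(k-d,0)$ and $\min(k+d,n)$. Let $\pi$ and $\varpi$ be the projections from $\{A\subset V\subset B\}$ to $X$ and $Y_d$, and put $\xi_{(d)}=\varpi_*\pi^*\xi$. Then [BM, Theorem 4.2] states that
$$I_d(\xi,\eta,\zeta)=\chi\big(Y_d,\ \xi_{(d)}\,\eta_{(d)}\,\zeta_{(d)}\big).\tag{4}$$

### 2.2 The coefficient of $\mathcal O^\varnothing$

Put $V_0=\langle\mathbf e_1,\dots,\mathbf e_k\rangle$ and $\tau=t_1\cdots t_k$. Restriction to the point $V_0$ extracts the coefficient of $\mathcal O^\varnothing$.

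Write $\lambda=\lambda_L\lambda_R$, where $\lambda_L$ has $k$ letters. If $\operatorname{dur}\lambda=d$, then $\lambda_L$ and $\lambda_R$ index Schubert classes of $\mathrm{Gr}(k-d,V_0)$ and $\mathrm{Gr}(d,\mathbb C^n/V_0)$. The second Grassmannian uses the characters $t_{k+1},\dots,t_n$. On either one, set
$$G(\alpha,\beta)=\chi(\mathcal O^\alpha\cdot\mathcal O^\beta\cdot\det\mathcal S).$$

**Proposition 3.** *If $\operatorname{dur}\lambda=\operatorname{dur}\mu=d$, then*
$$N_{\lambda\mu}^{\varnothing,d}=\tau^{-1}G(\lambda_L,\mu_L)\,G(\lambda_R,\mu_R).$$
*Otherwise $N_{\lambda\mu}^{\varnothing,d}=0$.*

*Proof.* The case $d=0$ is immediate, so let $d\ge1$.

*Step 1: a difference of two invariants.* Consider the Schubert varieties $H_j=\{V:\dim V\cap V_0\ge k-j\}$. By (4) and (G1), $I_e(\xi,\mathcal O_{H_j},1)=\chi(\xi\cdot\mathcal O_{H_{j+e}})$. Take (3) with $\zeta=\mathcal O_{H_0}$, and subtract (3) in degree $d-1$ with $\zeta=\mathcal O_{H_1}$. The sums telescope to
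$$(\xi\star\eta)_d|_{V_0}=I_d(\xi,\eta,\mathcal O_{H_0})-I_{d-1}(\xi,\eta,\mathcal O_{H_1}).\tag{5}$$

*Step 2: an ideal sheaf.* Define
$$Y=\{(A,B)\in Y_d:A\subset V_0\subset B\},$$
$$M=\{(A,B,V_1,V_2):(A,B)\in Y,\ A\subset V_1,V_2\subset B\}.$$
Let $\omega\in K_T(M)$ be the product of the pullbacks of $\xi$ via $V_1$ and of $\eta$ via $V_2$. By (4), the first term of (5) is $\chi(M,\omega)$.

Let $\widetilde Y$ be the Schubert variety of flags $A\subset A'\subset B'\subset B$ with $(A,B)\in Y$ and $(A',B')\in Y_{d-1}$. Its image in $Y_{d-1}$ equals $\varpi\pi^{-1}(H_1)$, because both are defined by
$$\dim A'/(A'\cap V_0)\le1,\qquad \dim V_0/(V_0\cap B')\le1.$$
By (4) and (G1), the second term of (5) is therefore $\chi(\widetilde M,\omega)$. Here $\widetilde M$ consists of a point of $\widetilde Y$ together with $V_1,V_2$ lying between $A'$ and $B'$.

The map $\widetilde M\to M$ has image $\Delta=\{\dim V_1\cap V_2\ge k-d+1\}$. Over the variety of triples $(A,B,V_1)$, it is a locally trivial family of projections of Schubert varieties. By (G1) it pushes $\mathcal O_{\widetilde M}$ forward to $\mathcal O_\Delta$. So (5) equals $\chi\big(M,\omega\cdot(1-\mathcal O_\Delta)\big)$.

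If $d>\min(k,n-k)$, then $\Delta=M$ and we get zero, as claimed. Otherwise $\Delta$ is the reduced zero divisor of $\det(V_1/A\to B/V_2)$, so
$$1-\mathcal O_\Delta=\frac{\det V_1\,\det V_2}{\det A\,\det B}.$$
Putting $\Phi(\xi)=(\xi\cdot\det\mathcal S)_{(d)}|_Y$, we obtain
$$(\xi\star\eta)_d|_{V_0}=\chi\big(Y,\ \Phi(\xi)\,\Phi(\eta)\,(\det A\det B)^{-1}\big).\tag{6}$$

*Step 3: computing $\Phi$.* We have $Y=\mathrm{Gr}(k-d,V_0)\times\mathrm{Gr}(d,\mathbb C^n/V_0)$, and $\det A\det B=\tau\,(\det\mathcal S\boxtimes\det\mathcal S)$.

If $\operatorname{dur}\gamma=d$, then $\pi\varpi^{-1}(X_{\gamma_L}\times X_{\gamma_R})=X_\gamma$, since the left side is a Schubert variety whose largest fixed point is indexed by $\gamma$. By (G1) and (G2),
$$\chi\big(Y,\Phi(\mathcal O^\lambda)\cdot(\mathcal O_{\gamma_L}\boxtimes\mathcal O_{\gamma_R})\big)=t^\lambda\delta_{\lambda\gamma}.$$
Now apply (G2) to the two factors of $Y$. It shows that $\Phi(\mathcal O^\lambda)$ equals $(\mathcal O^{\lambda_L}\det\mathcal S)\boxtimes(\mathcal O^{\lambda_R}\det\mathcal S)$ if $\operatorname{dur}\lambda=d$, and is zero otherwise. Substituting in (6) finishes the proof. ∎

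## 3. Puzzles with base $\varnothing$

From now on $d$ is fixed. Put
$$p_{\lambda\mu}^\nu=\sum_{P\in\mathcal P_{\lambda\mu}^{\nu,d}}(-1)^{\operatorname{ex}(P)}\operatorname{wt}(P).$$
In this signed sum, an equivariant piece contributes $1-t_j/t_i$.

**Proposition 4.** *We have $p_{\lambda\mu}^\varnothing=N_{\lambda\mu}^{\varnothing,d}$. If $d\le\min(k,n-k)$, then some $\mathcal P_{\lambda\mu}^{\varnothing,d}$ with $|\lambda|+|\mu|=nd$ contains a puzzle of excess $0$.*

*Proof.* If $\operatorname{dur}\mu<d$, both sides vanish. Assume $\operatorname{dur}\mu\ge d$. Divide a puzzle into the left triangle over $0^k$, the right triangle over $2^{n-k}$, and the parallelogram of positions $i\le k<j$.

*Step 1: the two triangles.* Let $c\in\{0,2\}$. Table 1 has the following property: if $a$ is a first label in row $c$ and $b$ is a second label in row $c$, then $ab$ occurs in no other row. Working upwards, all triangular pieces in the triangle over a constant base $c$ therefore come from row $c$.

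Colour each slanted edge by the rank at which its label occurs in that row. Each piece has the same multiset of colours on its left and on its right. Hence the two slanted sides of the triangle have the same multiset of colours, and no other colour occurs inside.

The word $\lambda^\flat$ uses only $0,2,3$, so the only triangular pieces in the left triangle are $00$ and $31$. The word $\mu^\sharp$ uses only $0,2,3,4$, so the only ones in the right triangle are $14$ and $22$.

In particular, the first $k$ letters of $\lambda^\flat$ lie in $\{0,3\}$, and the last $n-k$ letters of $\mu^\sharp$ lie in $\{4,2\}$. The latter forces $\operatorname{dur}\mu=d$. So the first $k$ letters of $\mu^\sharp$ lie in $\{0,3\}$.

*Step 2: the parallelogram.* Consider a rhombus with upper labels $ab$ and lower labels $a'b'$. The list of pieces gives three facts.

* If $b\in\{0,1\}$ and $a'\in\{1,2\}$, then $a'b'=ab$.
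* If $b\in\{0,3\}$ and $a'\in\{0,2\}$, then $a'b'=ab$.
* If $b=3$ and $a'=1$, then $ab=03$ and $a'b'=11$.

In each case the rhombus consists of two unmarked triangles. Its weight is $1$ in the first two cases and $t_j/t_i$ in the third.

We fill the strips $j=n,n-1,\dots,k+1$ in turn. Suppose the word along the northeast side of strip $j$ uses only $0,1,3$, with every $3$ before every $1$. This holds for $j=n$. By Step 1, the $/$ label at the southeast end of the strip is $1$ or $2$. Apply the three facts, moving northwest.

* If that label is $2$, then all $/$ labels of the strip are $2$, and the word passes through unchanged.
* If it is $1$, it stays $1$ until it meets the last $3$. Such a $3$ must exist, since $\lambda^\flat$ contains no $1$. That $3$ changes to $1$, the remaining $/$ labels are $0$, and the rest of the word is unchanged.

In both cases the hypothesis passes to the next strip. Thus the last $n-k$ letters of $\lambda^\flat$ lie in $\{0,2\}$, and $\operatorname{dur}\lambda=d$.

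Conversely, when $\operatorname{dur}\lambda=\operatorname{dur}\mu=d$, this procedure gives exactly one filling of the parallelogram. Its weight is
$$\prod_{j>k,\ \lambda_j=0}t_j\Big/\prod_{i\le k,\ \mu_i=2}t_i=t^{\lambda_R}t^{\mu_L}/\tau.\tag{7}$$

*Step 3: summing over the triangles.* Rename the colours of $00$ and $14$ as $0$, and those of $31$ and $22$ as $2$. By Step 2, the left triangle then has sides $\lambda_L,\mu_L$, and the right triangle has sides $\lambda_R,\mu_R$.

Read a rhombus as a map from its (northeast, southeast) colours to its (northwest, southwest) colours. In the right triangle this map is exactly $J(t_j/t_i)$. The rhombi form a wiring diagram for the longest permutation $w_0$ of $k+1,\dots,n$. Iterating (2) shows that the signed sum is the coefficient of $w_0\mathcal O^{\operatorname{rev}\lambda_R}=\mathcal O_{\lambda_R}$ in $\mathcal O^{\mu_R}$, where $\operatorname{rev}$ reverses a word. By (G2), this coefficient is $G(\lambda_R,\mu_R)/t^{\lambda_R}$.

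In the left triangle, with $z=t_j/t_i$, the map fixes $00$ and $22$ and sends
$$02\mapsto z\cdot02,\qquad 20\mapsto20+(1-z)\cdot02.$$
This is $J(z)$ conjugated by the product of the $t_l$ over the wires $l$ carrying a $0$. So the signed sum is
$$\frac{t^{\lambda_L}}{t^{\mu_L}}\cdot\frac{G(\lambda_L,\mu_L)}{t^{\lambda_L}}.$$
Multiplying the two sums by (7) gives the value in Proposition 3.

For the last claim, take $\operatorname{dur}\mu=d$, $\lambda_L=\operatorname{rev}\mu_L$ and $\lambda_R=\operatorname{rev}\mu_R$. Both triangles can be filled without equivariant pieces, which gives excess $0$. Moreover $|\lambda|+|\mu|=2d^2+d(k-d)+d(n-k-d)=nd$. ∎

## 4. R-matrices

### 4.1 Labels as weights

Let $\epsilon_1,\dots,\epsilon_4$ be an orthonormal basis of $\mathbb R^4$. We use the following simple roots of $D_4$, together with the negative $\sigma_0$ of the highest root:
$$\sigma_1=\epsilon_1-\epsilon_2,\quad\sigma_2=\epsilon_2-\epsilon_3,\quad\sigma_3=\epsilon_3-\epsilon_4,\quad\sigma_4=\epsilon_3+\epsilon_4,\quad\sigma_0=-\epsilon_1-\epsilon_2 .$$
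A subset $S\subset\{1,2,3,4\}$ stands for the weight with coordinates $+\frac12$ on $S$ and $-\frac12$ elsewhere. Table 2 identifies the labels in the three edge directions with the weight sets $\mathsf A,\mathsf B,\mathsf C$ of the three 8-dimensional representations. The integers $h$ are used in §5.

**Table 2.**

| label | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $\mathsf A$ (direction $/$) | 14 | ∅ | 34 | 24 | 13 | 1234 | 23 | 12 |
| $\mathsf B$ (direction $\backslash$) | $\epsilon_2$ | $\epsilon_1$ | $-\epsilon_3$ | $-\epsilon_4$ | $\epsilon_4$ | $-\epsilon_1$ | $-\epsilon_2$ | $\epsilon_3$ |
| $\mathsf C$ (horizontal) | 124 | 1 | 4 | 2 | 134 | 234 | 3 | 123 |
| $h$ on $\mathsf A$ | 0 | 0 | 0 | −1 | 2 | 2 | 2 | 2 |
| $h$ on $\mathsf B$ | 0 | 0 | 0 | 1 | −1 | 2 | 2 | 1 |
| $h$ on $\mathsf C$ | −1 | 0 | −1 | 0 | 0 | 0 | 0 | 1 |

Row $c$ of Table 1 lists the four solutions $(a_r,b_r)$ of $a+b=c$, in the order $b_0>b_1>b_2>b_3$ given by the positive roots. If $a+b\notin\mathsf C$, then $a+b$ has a coordinate $\pm\frac32$ and determines $(a,b)$.

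Let $U'_v(D_4^{(1)})$ be the quantum affine algebra, with generators $E_i,F_i,K_i^{\pm1}$ for $0\le i\le4$ and coproduct
$$E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i,\qquad K_i\mapsto K_i\otimes K_i .$$
For $\mathsf L\in\{\mathsf A,\mathsf B,\mathsf C\}$, the fundamental module $V_{\mathsf L}(x)$ has basis $\mathsf L$. The generators act on a basis vector $p$ as follows.

* $K_i$ multiplies $p$ by $v^{(p,\sigma_i)}$.
* $E_i$ sends $p$ to $x^{\delta_{i0}}$ times the basis vector $p+\sigma_i$ if $(p,\sigma_i)=-1$, and to zero otherwise.
* $F_i$ sends $p$ to $x^{-\delta_{i0}}$ times the basis vector $p-\sigma_i$ if $(p,\sigma_i)=1$, and to zero otherwise.

We use one standard theorem [Ka, §§8–9].

**(R)** For generic $x/y$, the module $V_{\mathsf L}(x)\otimes V_{\mathsf L'}(y)$ is absolutely irreducible and isomorphic to $V_{\mathsf L'}(y)\otimes V_{\mathsf L}(x)$. Normalize the isomorphisms to preserve tensor products of highest weight vectors. These *R-matrices* are rational in $x/y$, satisfy the Yang–Baxter equation, and are inverse to the R-matrices in the opposite direction. Hence two products of R-matrices that permute the tensor factors in the same way are equal.

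### 4.2 Explicit formulas

For fixed $c\in\mathsf C$, write $e_r=a_r\otimes b_r$ and $f_r=b_r\otimes a_r$. Put
$$\phi=\frac{v(1-z)}{1-v^2},\qquad\rho(z)=1+v\phi=z+v^{-1}\phi .$$

**Lemma 5.** *Let $z=v^{-4}x/y$. Define $R(z):V_{\mathsf A}(x)\otimes V_{\mathsf B}(y)\to V_{\mathsf B}(y)\otimes V_{\mathsf A}(x)$ by $a\otimes b\mapsto\phi\; b\otimes a$ if $a+b\notin\mathsf C$, and by*
$$e_r\longmapsto z\sum_{s<r}(-v)^{r-s}f_s+\rho(z)f_r+\sum_{s>r}(-v)^{r-s}f_s.\tag{8}$$
*Define $U:V_{\mathsf A}(v^4y)\otimes V_{\mathsf B}(y)\to V_{\mathsf C}(v^2y)$ by $e_r\mapsto(-v)^rc$, and by zero on the other basis vectors. Both are module maps, and $\ker R(1)=\ker U$.*

*Proof.* Both maps preserve weights. The claim about kernels follows from $\phi=0$ and $\rho=1$ at $z=1$.

Fix $\sigma=\sigma_i$ with $i\neq0$. Call $(p,\sigma)\in\{+,0,-\}$ the *type* of $p$. On pairs of basis vectors,
$$E_i(-,-)=F_i(+,+)=(-,+)+v^{-1}(+,-).$$
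On $(-,+)$ and $(+,-)$, both $E_i$ and $F_i$ have coefficients $v$ and $1$ respectively. We consider the possible total weights $w$.

(i) Suppose $(w,\sigma)=\pm1$. One of $E_i,F_i$ acts by zero. The other reflects both factors in $\sigma$, with coefficient $1$. If $w\in\mathsf C$, the reflection preserves ranks, because the differences $b_r-b_s$ with $r<s$ are positive roots other than $\sigma$. So both maps commute with $E_i$ and $F_i$ here.

(ii) Suppose $(w,\sigma)=0$ and $w\notin\mathsf C$. The weight space is one-dimensional, so it has type $(0,0)$ and is killed by $E_i$ and $F_i$.

(iii) The remaining weights form strings $c-\sigma,\ c,\ c+\sigma$ with $c\in\mathsf C$ and $(c,\sigma)=0$. For some $r$, the vectors $e_r$ and $e_{r+1}$ have types $(-,+)$ and $(+,-)$. The other two have type $(0,0)$. Write $R_{s,r}$ for the coefficient of $f_r$ in $R(z)e_s$. The required identities are
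$$R(z)(e_r+v^{-1}e_{r+1})=\phi\,(v^{-1}f_r+f_{r+1}),$$
$$R_{s,r}+vR_{s,r+1}=\phi\,(v\delta_{s,r}+\delta_{s,r+1}),\qquad U(e_r+v^{-1}e_{r+1})=0 .$$
They follow directly from the definitions and the two expressions for $\rho$.

Now let $i=0$. Extend the indices by $e_{r-4}=(y/x)e_r$ and $f_{r-4}=(y/x)f_r$. Since $y/x=v^{-4}z^{-1}$, formula (8) holds with $r,s$ ranging over any four consecutive integers. When $z=1$, so does the formula for $U$.

If $(c,\sigma_0)=-1$, then $b_0=\epsilon_1$ and $b_1=\epsilon_2$. The operator $E_0$ sends $e_r\mapsto xe'_{r-2}$ and $f_r\mapsto xf'_{r-2}$, where primes refer to $c+\sigma_0$, and $F_0$ is its inverse. This gives case (i), with parameter $v^{-2}x=v^2y$ on the target of $U$. For weights outside $\mathsf C$, cases (i) and (ii) are immediate.

If $(c,\sigma_0)=0$, then $e_{-1}$ and $e_0$ have types $(-,+)$ and $(+,-)$. After cancelling a common factor, the required identities are those of (iii) with $r=-1$. ∎

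**Lemma 6.** *Let $R_{\mathsf L}:V_{\mathsf L}(x)\otimes V_{\mathsf L}(y)\to V_{\mathsf L}(y)\otimes V_{\mathsf L}(x)$ be the R-matrix, and let $z=y/x$.*

1. *$R_{\mathsf L}$ fixes every $p\otimes p$.*
2. *If $p-p'$ is a positive root, then $e=p\otimes p'$ and $f=p'\otimes p$ span a weight space, and*
$$R_{\mathsf L}e=\frac{(1-v^2)e+v(1-z)f}{1-v^2z},\qquad R_{\mathsf L}f=\frac{v(1-z)e+(1-v^2)zf}{1-v^2z}.$$
3. *In labels, $R_{\mathsf B}(3\otimes4)=z\,(3\otimes4)+O(v)$.*

*Proof.* Part 1 follows by applying the operators $F_i^2$, $i\ne0$, to the highest weight vector.

For part 2, triality lets us take $\mathsf L=\mathsf B$. The total weight $p+p'$ is a root. As in case (i) above, the matrix of $R_{\mathsf B}$ in the basis $e,f$ is unchanged by reflection in a simple root $\sigma$ with $(p+p',\sigma)=\pm1$. So it depends only on whether $p+p'$ is positive or negative.

For each sign there is a pair with $p-p'=\sigma_1$ and a pair with $p-p'=-\sigma_0$. Applying $F_1$, respectively $E_0$, to $p\otimes p$ gives
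$$R_{\mathsf B}(e+vf)=e+vf,\qquad R_{\mathsf B}(vy\,e+xf)=vx\,e+yf.$$
Solving these equations gives part 2.

For part 3, work over the ring of rational functions regular at $v=0$. For each $p'\in\mathsf B$, choose $i\in\{0,\dots,4\}$ with $(p',\sigma_i)=-1$, and put $p=-p'-\sigma_i$. Then
$$vE_i(p\otimes p')\equiv x^{\delta_{i0}}\,(-p')\otimes p'\pmod v .$$
These eight vectors therefore form a basis of the zero weight space over this ring. By part 2 their images are regular, so $R_{\mathsf B}$ is regular at $v=0$ on that space.

Now take $p'=\epsilon_4$ and $i=3$, so that $p=-\epsilon_3$. Part 2 gives $R_{\mathsf B}(p\otimes p')\equiv z\,p\otimes p'$. Applying $vE_3$ gives part 3. ∎

### 4.3 The exchange relation

Put $A_j=V_{\mathsf A}(v^4t_j)$, $B_j=V_{\mathsf B}(t_j)$ and $C_j=V_{\mathsf C}(v^2t_j)$. We omit tensor signs between modules. Let
$$\Sigma(t):A_1\cdots A_nB_1\cdots B_n\longrightarrow A_1B_1\cdots A_nB_n$$
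move $B_i$ past $A_j$ by $R(t_j/t_i)$ for all $i<j$. Set $\Pi(t)=U^{\otimes n}\Sigma(t)$. A matrix entry of $\Pi(t)$ is a sum over labellings of the puzzle grid, with $R(t_j/t_i)$ at position $(i,j)$ and $U$ at each base triangle.

**Lemma 7.** *Let $z=t_{i+1}/t_i$, and let each $R_{\mathsf L}$ act on the factors numbered $i,i+1$. Then*
$$\rho(z)\;\Pi(s_it)\,(R_{\mathsf A}\otimes R_{\mathsf B})=\rho(z^{-1})\;R_{\mathsf C}\,\Pi(t).\tag{9}$$

*Proof.* By Lemma 5, $R(z)$ is a scalar multiple of an R-matrix. Let $Q$ be the product of four R-matrices that exchanges the blocks $A_iB_i$ and $A_{i+1}B_{i+1}$. Let $Q'$ likewise exchange $B_iA_i$ and $B_{i+1}A_{i+1}$. For $2n$ independent spectral parameters, (R) gives two facts:

* $\Sigma(s_it)(R_{\mathsf A}\otimes R_{\mathsf B})$ is a scalar multiple of $Q\,\Sigma(t)$;
* $(R\otimes R)\,Q=Q'\,(R\otimes R)$, where $R\otimes R$ acts inside the two blocks.

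Both specialize to our parameters. Indeed, the only crossings of an $A_j$ with its own $B_j$ occur in $R\otimes R$, and $R(z)$ is polynomial in $z$.

Since $\ker R(1)=\ker U$, the second fact shows that $Q$ induces a module map $C_iC_{i+1}\to C_{i+1}C_i$. By (R), this map is a multiple of $R_{\mathsf C}$. Hence the left side of (9) is a scalar multiple of the right side.

To find the scalar, take the entry with all boundary labels equal to $1$. The label $1$ is the lowest weight of $\mathsf A$ and the highest weight of $\mathsf B$. By weight conservation, a rhombus whose two left edges are labelled $1$ therefore has its two right edges labelled $1$. So only the constant labelling contributes, and this entry of $\Pi(t)$ is $\prod_{l<m}\rho(t_m/t_l)\neq0$. The corresponding entries of the two sides of (9) agree. ∎

## 5. The limit $v\to0$

### 5.1 Rescaling

Adjoin two basis vectors $\mathbf a,\mathbf b$ to $\mathbb R^4$. Lift $a\in\mathsf A$, $b\in\mathsf B$ and $c\in\mathsf C$ to
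$$\hat a=\mathbf a+\sum_{i\in S}\epsilon_i,\qquad\hat b=\mathbf b+b,\qquad\hat c=\mathbf a+\mathbf b+\sum_{i\in S}\epsilon_i,$$
where $S$ is the corresponding subset in Table 2. The maps $R$, $U$ and $R_{\mathsf L}$ preserve the sum of the lifts.

Define a skew form $\Omega$ by
$$\Omega(\mathbf a,\mathbf b)=\tfrac12,\qquad\big(\Omega(\mathbf a,\epsilon_j)\big)_j=\big(-\tfrac12,-\tfrac12,\tfrac32,-\tfrac12\big),\qquad\big(\Omega(\epsilon_j,\mathbf b)\big)_j=(0,1,1,-1),$$
$$\Omega(\epsilon_1,\epsilon_j)=0,\qquad\Omega(\epsilon_2,\epsilon_3)=\Omega(\epsilon_3,\epsilon_4)=\Omega(\epsilon_4,\epsilon_2)=1 .$$
The values $\kappa(ab)=\Omega(\hat a,\hat b)$ are as follows.

**Table 3.**

| | $b=0$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $a=0$ | 0 | −1 | −1 | 0 | −1 | 0 | −1 | 0 |
| 1 | 0 | 0 | −1 | 1 | 0 | 1 | 1 | 2 |
| 2 | 0 | 0 | 0 | 0 | 1 | 1 | 1 | 1 |
| 3 | 1 | 0 | −1 | 2 | −1 | 1 | 0 | 2 |
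| 4 | 0 | 1 | 0 | 1 | 2 | 2 | 3 | 3 |
| 5 | 1 | 1 | 0 | 2 | 1 | 2 | 2 | 3 |
| 6 | 1 | 2 | 0 | 3 | 2 | 3 | 4 | 5 |
| 7 | 1 | 1 | −1 | 3 | 0 | 2 | 2 | 4 |

For a tensor of basis vectors $w=w_1\otimes\dots\otimes w_m$, put
$$\iota(w)=-\tfrac12\sum_{l<l'}\Omega(\hat w_l,\hat w_{l'}),\qquad\theta(w)=v^{\iota(w)}(-v)^{\sum_lh(w_l)}.$$
For any of our maps, a tilde means that the entry from $w$ to $w'$ is multiplied by $\theta(w')/\theta(w)$. This rescaling respects composition. It also respects tensoring with identity maps, because sums of lifts are preserved. So (9) holds for the rescaled maps.

**Lemma 8.** *The entries of $\widetilde\Pi(t)$ are regular at $v=0$. At $v=0$, the entry from $\alpha\otimes\beta$ to $\gamma$ is $\sum_P(-1)^{\operatorname{ex}(P)}\operatorname{wt}(P)$, summed over the puzzles with sides $\alpha,\beta$ and base $\gamma$. Each such puzzle has excess $\iota(\gamma)-\iota(\alpha\otimes\beta)$.*

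*Proof.* For an entry $ab$ of rank $r$ in row $c$ of Table 1, put $g=r+h(c)-h(a)-h(b)$. Tables 1–3 give:

| entry | unmarked | △, except 66 | 66 | ▽ | 77 |
|---|---|---|---|---|---|
| $(\kappa/2,\ g)$ | $(0,0)$ | $(1,-1)$ | $(2,-2)$ | $(1,1)$ | $(2,0)$ |

Set $u^\pm(ab)=v^{\kappa/2}(-v)^{\pm g}$. Both are regular at $v=0$. There $u^+$ equals $(-1)^{\kappa/2}$ if the piece may point up, and equals zero otherwise. The same holds for $u^-$ and pointing down.

The entry of $\widetilde U$ from $a\otimes b$ to $c$ is $u^+(ab)$. The entry of $\widetilde R(z)$ from $e_r$ to $f_s$ is $u^+(a_rb_r)\,u^-(a_sb_s)$ multiplied by $z$, $\rho(z)$ or $1$, according as $r>s$, $r=s$ or $r<s$. At $v=0$ we have $\rho(z)=1$.

If $ab$ is not in Table 1, the entry of $\widetilde R(z)$ is $v^{\kappa+1}(1-z)/(1-v^2)$. By Table 3, $\kappa\ge-1$, with equality exactly for the eight equivariant pieces. This proves the first two claims.

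Finally, passing down through a triangular piece changes $\iota$ by $\kappa/2$. Passing through an equivariant piece changes it by $-1$. The total change is the excess. ∎

### 5.2 The boundary

Call the following ordered pairs of labels *ascents*:
$$\mathsf A:\ 03,\ 02,\ 32;\qquad\mathsf B:\ 03,\ 04,\ 02,\ 32,\ 42;\qquad\mathsf C:\ 02 .$$
For each ascent $pp'$, direct substitution shows that
$$p-p'\text{ is a positive root},\qquad\Omega(\hat p,\hat p')=1.\tag{10}$$
By Lemma 6, $\widetilde R_{\mathsf L}$ is regular at $v=0$ on the corresponding weight spaces. At $v=0$ it fixes every repeated letter and acts on an ascent and its reverse by
$$pp'\mapsto pp',\qquad p'p\mapsto z\cdot p'p+(1-z)\cdot pp'.\tag{11}$$

For every $b\in\mathsf B$ we have $\iota(b\otimes(-b))=-\Omega(b,\mathbf b)\ge-1$ and $h(b)+h(-b)\ge0$. Both are equalities for the labels $3\otimes4$. So rescaling introduces no negative powers of $v$ in Lemma 6(3), and at $v=0$
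$$\widetilde R_{\mathsf B}:\ 34\mapsto z\cdot34.\tag{12}$$

**Proposition 9.** *With the coefficients $J$ of (2), for every $i$ and all $\lambda,\mu,\nu$,*
$$\sum_{\lambda',\mu'}J_\lambda^{\lambda'}J_\mu^{\mu'}\;s_i\big(p_{\lambda'\mu'}^\nu\big)=\sum_{\nu'}p_{\lambda\mu}^{\nu'}\,J_{\nu'}^\nu.\tag{13}$$

*Proof.* If $\operatorname{dur}\mu<d$, both sides vanish, since only $\mu'\subseteq\mu$ occur. Assume $\operatorname{dur}\mu\ge d$. This says exactly that every $3$ precedes every $4$ in $\mu^\sharp$.

Take the entry of the rescaled identity (9) from $\lambda^\flat\otimes\mu^\sharp$ to $\nu$, and set $v=0$. We identify the three boundary operators.

On the base, (11) is $J(z)$.

In $\lambda^\flat$, the adjacent pair $23$ does not occur. So (11) sends $\lambda^\flat$ to $\sum J_\lambda^{\lambda'}(\lambda')^\flat$.

In $\mu^\sharp$, the adjacent pairs $23$, $40$ and $43$ do not occur. Unless letters $i,i+1$ are $34$, formula (11) sends $\mu^\sharp$ to $\sum J_\mu^{\mu'}(\mu')^\sharp$, and every $\mu'$ that occurs has $\operatorname{dur}\mu'\ge d$. If those letters are $34$, then (12) omits the term $\mu'=s_i\mu$. In that case $\operatorname{dur}(s_i\mu)<d$, so the omitted term contributes zero to (13).

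Lemma 8 now gives (13). ∎

## 6. Proof of Theorem 1

Define a $\Gamma$-bilinear map $m$ on $K_T(X)$ by $m(\mathcal O^\lambda,\mathcal O^\mu)=\sum_\nu p_{\lambda\mu}^\nu\mathcal O^\nu$. Multiply (13) by $s_i(\mathcal O^\nu)$ and sum over $\nu$. By (2), the result is
$$s_i\,m(s_i\mathcal O^\lambda,s_i\mathcal O^\mu)=m(\mathcal O^\lambda,\mathcal O^\mu).$$
So $m$ commutes with $S_n$. By (G4), so does the bilinear map $D(\xi,\eta)=m(\xi,\eta)-(\xi\star\eta)_d$.

By Proposition 4, $D(\xi,\eta)|_{V_0}=0$ for all $\xi,\eta$. Hence, for every $w\in S_n$,
$$D(\xi,\eta)|_{wV_0}=w\big(D(w^{-1}\xi,w^{-1}\eta)|_{V_0}\big)=0 .$$
Every fixed point has the form $wV_0$, and restriction to the fixed points is injective. Therefore $D=0$, that is,
$$N_{\lambda\mu}^{\nu,d}=\sum_{P\in\mathcal P_{\lambda\mu}^{\nu,d}}(-1)^{\operatorname{ex}(P)}\operatorname{wt}(P).$$

It remains to compute the excess. We may assume $d\le\min(k,n-k)$, since otherwise there are no puzzles. By Lemma 8, the excess is $\iota(\nu)-\iota(\lambda^\flat\otimes\mu^\sharp)$.

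Adding a box to $\lambda$, to $\nu$, or to a partition $\mu$ with $\operatorname{dur}\mu\ge d$ reverses one adjacent ascent in the corresponding boundary word. By (10), this increases $\iota$ by $1$. Thus
$$\iota(\nu)-\iota(\lambda^\flat\otimes\mu^\sharp)=|\nu|-|\lambda|-|\mu|+C,$$
where $C$ depends only on $k,n,d$. The puzzle of excess $0$ in Proposition 4 shows that $C=nd$. ∎

## References

* [BEMT] A. Bertiger, D. Ehrlich, E. Milićević, K. Taipale, *An equivariant quantum Pieri rule for the Grassmannian on cylindric shapes*, arXiv:2010.15395.
* [BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
* [Bu] A. Buch, *Mutations of puzzles and equivariant cohomology of two-step flag varieties*, Ann. of Math. 182 (2015).
* [BCMP1] A. Buch, P.-E. Chaput, L. Mihalcea, N. Perrin, *A Chevalley formula for the equivariant quantum K-theory of cominuscule varieties*, Algebr. Geom. 5 (2018).
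* [BCMP2] A. Buch, P.-E. Chaput, L. Mihalcea, N. Perrin, *Positivity of minuscule quantum K-theory*, arXiv:2205.08630.
* [BM] A. Buch, L. Mihalcea, *Quantum K-theory of Grassmannians*, Duke Math. J. 156 (2011).
* [FGLX] N. Fan, P. Guo, C. Li, R. Xiong, *Schubert calculus in the eye of the storm*, arXiv:2611.25956.
* [GKM] V. Gorbounov, C. Korff, L. Mihalcea, *Quantum K-structure constants and cylindric Grothendieck polynomials for Grassmannians*, arXiv:2610.31607.
* [GK] W. Graham, S. Kumar, *On positivity in T-equivariant K-theory of flag varieties*, IMRN (2008).
* [Ho] *Hook multiplication in the quantum K-theory of Grassmannians*, arXiv:2601.08038.
* [Ka] M. Kashiwara, *On level-zero representations of quantized affine algebras*, Duke Math. J. 112 (2002).
* [KZ1] A. Knutson, P. Zinn-Justin, *Schubert puzzles and integrability I: invariant trilinear forms*, arXiv:1706.10019.
* [KZ2] A. Knutson, P. Zinn-Justin, *Schubert puzzles and integrability II: multiplying motivic Segre classes*, arXiv:2102.00563.
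* [LLSY] C. Li, Z. Liu, J. Song, M. Yang, *On Seidel representation in quantum K-theory of the Grassmannian*, preprint, 2022.
* [MNS] L. Mihalcea, H. Naruse, C. Su, *Left Demazure–Lusztig operators on equivariant (quantum) cohomology and K-theory*, IMRN (2022).
* [NNS] S. Naito, D.-K. Nguyen, D. Sagaki, *Pieri formula for the torus-equivariant quantum K-theory of flag manifolds of type A*, arXiv:2611.29505.
* [PY] O. Pechenik, A. Yong, *Equivariant K-theory of Grassmannians*, Forum Math. Pi 5 (2017).
* [WZ] M. Wheeler, P. Zinn-Justin, *Littlewood–Richardson coefficients for Grothendieck polynomials from integrability*, arXiv:1607.02396.
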